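\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\YM}{\mathcal{YM}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\g}{\mathfrak g_E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\Dir}{\slashed D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Above the parabolic gap]{Deformation to instantons on the 4-sphere above the parabolic gap}
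\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the parabolic gap theorem of Dayaprema and Waldron on the 4-sphere to all energies. On any $\SU(r)$-bundle, we show that every connection is carried to an instanton by Yang-Mills flow, provided that an arbitrarily small error in a scale-critical norm is allowed for a finite time. On the $\SU(2)$-bundle of charge $\kappa$, we prove that every sublevel set of the energy is $|\kappa|$-connected relative to the space of instantons. This connectivity is optimal at every level above $4\pi^2(|\kappa|+2)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E\to S^4$ be an $\SU(r)$-bundle of charge $\kappa$, with $r\ge2$. The Yang-Mills energy
$$\YM(A)=\frac12\int_{S^4}|F_A|^2\,dV$$
of a connection on $E$ is at least $4\pi^2|\kappa|$, with equality exactly for \emph{instantons}. Its downward gradient flow is the \emph{Yang-Mills flow}
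\begin{equation}\label{ymf}
\partial_tA=-D_A^*F_A,
\end{equation}
whose smooth solutions exist for all time by a theorem of Waldron \cite{W}.

Fix an integer $\ell\ge3$. Let $\cA_c$ be the space of $H^\ell$ connections on $E$ with $\YM(A)<c$, and let $\cI$ be the space of instantons. Building on the elliptic gap theorem of Gursky, Kelleher, and Streets \cite{GKS}, Dayaprema and Waldron proved the following \emph{parabolic gap theorem}.

\begin{thm}[{\cite[Theorem 1.1]{DW}}]\label{thm:DW}
Let $c=4\pi^2(|\kappa|+2)$. Each solution of (\ref{ymf}) starting in $\cA_c$ converges to an instanton, smoothly if the initial connection is smooth. The flow defines a deformation retraction of $\cA_c$ onto $\cI$.
\end{thm}

There is a version on ALE spaces \cite{DW2}. Above the threshold, Waldron and Yin \cite{WY} have enlarged the \emph{elliptic} gap for $\SU(2)$ by some $\eps_\kappa>0$. Tribe \cite{Tr} has proved convergence at all energies for $\SO(4)$-equivariant connections on the trivial $\SU(2)$-bundle, and has raised the possibility of extending the parabolic gap phenomenon to higher energy without symmetry.

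Theorem \ref{thm:DW} makes one assertion about individual trajectories and another about families. This paper gives a version of each with no hypothesis on the energy.

\subsection{Convergence from an arbitrary connection}

Non-minimal Yang-Mills connections \cite{SSU} are stationary under (\ref{ymf}), so some perturbation of the flow is unavoidable. We measure it in the norm
$$\|w\|_{H^{-1}_A}=\sup\Big\{\int\la w,b\ra\ \Big|\ \|b\|_{H^1_A}^2:=\|\nabla_Ab\|_{L^2}^2+\|b\|_{L^2}^2\le1\Big\}.$$
This norm scales like $\|F_A\|_{L^2}$, so an error does not become small merely by being concentrated on a small bubble.

\begin{thm}\label{thm:flow}
Let $A_0$ be any smooth connection on an $\SU(r)$-bundle $E\to S^4$, and let $\eta>0$. There exist $T<\infty$ and a piecewise smooth path $A(t)$, $t\ge0$, with $A(0)=A_0$, such that:
\begin{enumerate}
\item $\|\partial_tA+D_A^*F_A\|_{H^{-1}_A}\le\eta$ for $0\le t\le T$;
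\item $\YM(A(t'))\le\YM(A(t))+\eta$ whenever $t\le t'$;
\item for $t\ge T$, $A(t)$ solves (\ref{ymf}) and converges smoothly to an instanton on $E$.
\end{enumerate}
\end{thm}

Thus no non-minimal Yang-Mills connection or bubble tree traps the flow in a manner that survives small errors. The statement is in the spirit of the piecewise mean curvature flow of Colding and Minicozzi \cite{CM}.

\subsection{Deformation of families}

Theorem \ref{thm:flow} rests on part (a) of the next result. Parts (b) and (c) show how much of the deformation retraction persists for $\SU(2)$.

\begin{thm}\label{thm:sub}
Let $4\pi^2|\kappa|<c\le\infty$.
\begin{enumerate}
\item[(a)] For every $r$, each path component of $\cA_c$ contains an instanton.
\item[(b)] For $r=2$, the pair $(\cA_c,\cI)$ is $|\kappa|$-connected. That is, for $i\le|\kappa|$, every map $(D^i,\partial D^i)\to(\cA_c,\cI)$ is homotopic within $\cA_c$, relative to $\partial D^i$, to a map into $\cI$.
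\item[(c)] For $r=2$ and every $c>4\pi^2(|\kappa|+2)$, the pair $(\cA_c,\cI)$ is not $(|\kappa|+1)$-connected.
\end{enumerate}
\end{thm}

The same statements hold after dividing by based gauge transformations.

The closest earlier work is that of Taubes. He proved that a non-minimal $\SU(2)$ Yang-Mills connection has index at least $2|\kappa|+2$ \cite{T1}, used min-max theory for paths to show that the $\SU(2)$ and $\SU(3)$ moduli spaces are connected \cite{T2}, and deformed arbitrary families to instantons after increasing the charge \cite{T3}. For $c=\infty$, part (b) is a form of the Atiyah-Jones conjecture \cite{AJ}, proved by Boyer, Hurtubise, Mann, and Milgram \cite{BHMM} through dimension $\lfloor|\kappa|/2\rfloor-2$. Our concern is with finite $c$. There the issue is whether a deformation must cross an energy barrier, which the topology of the moduli space does not decide.

We do not prove that the unperturbed flow converges to an instanton for generic initial data, nor do we determine the connectivity of $(\cA_c,\cI)$ for $r\ge3$.

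\subsection{Method}

Following Sacks and Uhlenbeck \cite{SU}, we add a subcritical term to the energy, but only for $F^+$. This preserves the cancellation behind Taubes's index bound \cite{T1}, which comes from averaging the Hessian over the quaternions. Anti-self-dual bubbles can still form. To prevent this, we add a small multiple of
$$P(A)=-\frac12\iint|x-y|\,\rho_A(x)\rho_A(y),\qquad\rho_A=|F_A^-|^2-|F_A^+|^2.$$
The first variation of $P$ makes small bubbles expand. The key observation, Lemma \ref{lemma:P}, is that the quaternionic average of its second variation is very negative on all deformations of a bubble other than translations.

\section{Preliminaries}

\subsection{Conventions}

We orient the unit sphere $S^4\subset\R^5$ so that $k:=\kappa\ge0$. Then
$$\YM(A)=4\pi^2k+\|F_A^+\|^2,$$
where $\|\cdot\|$ is the $L^2$ norm. We write $\|\cdot\|_p$ for the $L^p$ norm and $\Delta=\operatorname{div}\nabla$. Distances $|x-y|$ and balls $B_s(x)$ on $S^4$ are chordal.

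The variational arguments take place among $W^{1,6}$ connections, with $W^{2,6}$ gauge transformations. Since the sublevel sets are open, a homotopy constructed there can be mollified to one in $H^\ell$. Given $\eps>0$, set
$$W(\phi)=|\phi|^2+\eps|\phi|^6,\qquad\cE(A)=\int W(F_A^+).$$
For $\omega\in\Lambda^+\otimes\g$, define $\omega\#a$ by $\la\omega\#a,b\ra=\la\omega,[a\wedge b]\ra$. Primes denote variations with respect to $A$, so that
\begin{equation}\label{Ehess}
\cE''(a,b)=\int W''(F^+)(D^+a,D^+b)+\la W'(F^+)\#a,b\ra.
\end{equation}
We have $\rho_A\,dV=\operatorname{Tr}F_A\wedge F_A$. The Chern-Simons formula therefore gives, for a fixed $C^1$ function $v$,
\begin{equation}\label{rhovar}
\int v\rho'(a)=\int dv(J(a)),\qquad\int v\rho''(a,b)=2\int\la dv\wedge a,*Db\ra.
\end{equation}
Here $J(a)$ is the vector field defined by $\la J(a),X\ra=2\la a,\iota_X{*F}\ra$.

\subsection{Compactness}

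\begin{lemma}\label{lemma:cpt}
Let $A_n$ be connections with $\|F_n\|+\|F_n^+\|_6$ bounded. After passing to a subsequence, there are a finite set $\Sigma$, integers $k_x\ge1$ for $x\in\Sigma$, and a $W^{1,6}$ connection $A_\infty$ on a bundle over $S^4$, as follows. Modulo gauge, $A_n\to A_\infty$ weakly in $W^{1,6}_{loc}(S^4\setminus\Sigma)$, hence locally uniformly, and as measures
$$\rho_{A_n}\to\rho_{A_\infty}+8\pi^2\sum_{x\in\Sigma}k_x\delta_x.$$
\end{lemma}

\begin{proof}
This is the usual argument \cite[\S4.4]{DK}. On a ball with $\int|F|^2\le\eps_0$, use Uhlenbeck's Coulomb gauge \cite{U1}. The elliptic system $d^*A=0$, $d^+A=F^+-(A\wedge A)^+$ gives an interior $W^{1,6}$ bound by a constant times $\|F\|+\|F^+\|_6$, with norms taken on the ball. This yields convergence away from the finitely many concentration points. The limit extends over them as a $W^{1,2}$ connection by \cite{U2}, and as a $W^{1,6}$ connection by the same system. Since $|F_n^+|^2$ is uniformly integrable, the limits of $\rho_{A_n}$ and $|F_n|^2$ have the same atoms. These lie in $8\pi^2\mathbb Z$ by the Chern-Simons formula.
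\end{proof}

Call $\omega\in\Lambda^+\otimes\mathfrak{su}(r)$ \emph{nonabelian} if its three components do not all commute. For $r=2$, the centralizer of such an element is zero.

\begin{lemma}\label{lemma:crit}
In Lemma \ref{lemma:cpt}, suppose also that $\cE(A_n)\to e>0$, and that there are self-dual forms $\omega_n$ and numbers $\gamma_n\to0$ with
$$|\omega_n-W'(F_n^+)|\le\gamma_n,\qquad|D_n^*\omega_n|\le\gamma_n|F_n|.$$
Then $A_\infty$ is a critical point of $\cE$, smooth in a suitable gauge, with $\cE(A_\infty)=e$. We have $\omega_n\to\omega_\infty:=W'(F_\infty^+)$ in $W^{1,6}_{loc}(S^4\setminus\Sigma)$, and $F_n^+\to F_\infty^+$ locally uniformly there. Moreover, $F_\infty^+$ is nonabelian on a nonempty open set.
\end{lemma}

\begin{proof}
Since $D^*$ has injective symbol on $\Lambda^+$, we have $\omega_n\in W^{1,6}$. The Weitzenb\"ock formula \cite{BL} reads
\begin{equation}\label{weitz}
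2\|D^*\omega\|^2=\|\nabla\omega\|^2+4\|\omega\|^2-\int\la F^+,[\![\omega,\omega]\!]\ra,
\end{equation}
where $[\![\omega,\omega]\!]$ is formed from commutators of the components of $\omega$. The last term is at most $C\|F^+\|_6\|\omega\|_{12/5}^2$ in size, and $\omega_n$ is bounded in $L^{6/5}$. By interpolation and the Kato and Sobolev inequalities, $\omega_n$ is bounded in $L^4$. Hence $F_n^+$ is bounded in $L^{20}$.

Away from $\Sigma$, elliptic estimates bound $\omega_n$ in $W^{1,6}_{loc}$. This gives locally uniform convergence of $\omega_n$, and of $F_n^+$ because $W'$ is a diffeomorphism. The same estimates applied to $\omega_n-\omega_\infty$ give strong convergence. The $L^{20}$ bound implies $\cE(A_\infty)=e$. The equation $D^*\omega_\infty=0$ extends over $\Sigma$ since $\omega_\infty\in L^4$, and smoothness follows by bootstrapping in Coulomb gauge. If $\omega_\infty$ were nowhere nonabelian, (\ref{weitz}) would force $\omega_\infty=0$, contrary to $e>0$.
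\end{proof}

\subsection{Quaternionic averaging}\label{ss:spin}

We recast the averaging argument of \cite{T1} on the round sphere. Regard the half-spin bundles $\Sp^\pm$ as real bundles of rank four, with a right action of $\HH$ commuting with Clifford multiplication. The Dirac operator
$$\Dir=\Dir_A:\Gamma(\Sp^-\otimes\g)\to\Gamma(\Sp^+\otimes\g)$$
is $\HH$-linear and has quaternionic index $rk$ \cite{AHS}. The symbol $\sum_q$ always denotes the sum over $q\in\{1,\mathbf i,\mathbf j,\mathbf k\}$. For $\psi,\xi\in\Sp^-_x$, we have
\begin{equation}\label{avg}
\sum_q\la\psi q,\xi\ra^2=|\psi|^2|\xi|^2,
\end{equation}
which may be polarized in either variable.

For each $z\in S^4$ there is a twistor spinor $\sigma\in\Gamma(\Sp^+)$, corresponding to a constant spinor under stereographic projection from $z$, with
$$\nabla_X\sigma=X\cdot\tau\ \text{ for some }\tau\in\Gamma(\Sp^-),\qquad|\sigma|^2=\Omega:=1-x\cdot z.$$
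To $\psi\in\Gamma(\Sp^-\otimes\g)$ we associate the $\g$-valued 1-form $a_\psi(X)=\la\psi,X\cdot\sigma\ra$. Define
$$Lv=\Omega\Delta v-2\la d\Omega,dv\ra,$$
and note that $L\Omega=-2\Omega^2$.

\begin{lemma}\label{lemma:spin}
For $\omega\in\Lambda^+\otimes\g$ and $v\in C^2(S^4)$, we have
\begin{gather}
\la\omega,D^+a_\psi\ra=\tfrac12\la\Dir\psi,\omega\cdot\sigma\ra,\qquad|D^+a_\psi|\le|\Dir\psi|,\label{s1}\\
\sum_q\la\omega\#a_{\psi q},a_{\psi q}\ra=0,\qquad\sum_q|\omega\#a_{\psi q}|^2=2\Omega\,|[\omega,\psi]|^2,\label{s2}\\
\sum_q\int v\rho''(a_{\psi q},a_{\psi q})=2\int|\psi|^2Lv+O\big(\|dv\|_\infty\|\psi\|\|\Dir\psi\|\big).\label{s3}
\end{gather}
Here $[\omega,\psi]\in\Lambda^+\otimes\Sp^-\otimes\g$ is the componentwise bracket.
\end{lemma}

\begin{proof}
In an orthonormal frame, $\sum_\nu\omega_{\mu\nu}e_\nu\cdot\sigma=-\frac12e_\mu\cdot\omega\cdot\sigma$. The terms of $Da_\psi$ involving $\tau$ are anti-self-dual. This gives (\ref{s1}), since $|\omega\cdot\sigma|^2=2\Omega|\omega|^2$.

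Where $\sigma\ne0$, the map $\psi\mapsto a_\psi$ multiplies lengths by $\Omega^{1/2}$. It carries $\mathbf i,\mathbf j,\mathbf k$ to anticommuting complex structures $I_1,I_2,I_3$ whose K\"ahler forms span $\Lambda^+$. In the corresponding basis, $\omega\#a=\pm2^{-1/2}\sum_\alpha I_\alpha[\omega_\alpha,a]$. The conjugates of any $I_\alpha$ by $1,I_1,I_2,I_3$ sum to zero, which gives (\ref{s2}).

For (\ref{s3}), substitute $*Da=2D^+a-Da$ in (\ref{rhovar}) and integrate by parts:
$$\int\la dv\wedge a,Da\ra=\int-\tfrac12|a|^2\Delta v+\nabla^2v(a,a)+\la\operatorname{div}a,a(\nabla v)\ra.$$
We have $\operatorname{div}a_\psi=-\la\Dir\psi,\sigma\ra-4\la\psi,\tau\ra$ and $d\Omega(X)=-2\la\tau,X\cdot\sigma\ra$. By (\ref{avg}), the three integrands sum over $q$ to $|\psi|^2$ times $-2\Omega\Delta v$, $\Omega\Delta v$, and $2\la d\Omega,dv\ra$, respectively, up to a term containing $\Dir\psi$.
\end{proof}

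\begin{lemma}\label{lemma:V}
If $F_A^+\not\equiv0$, the space $V_A=\{\psi\in W^{1,6}\mid\Dir\psi\in(F^+\cdot\sigma)\HH\}$ has quaternionic dimension at least $rk+1$. For $\psi\in V_A$ and any self-dual $\omega\in W^{1,6}$,
$$\|\Dir\psi\|_6\int\Omega\la\omega,F^+\ra\le C\|F^+\|_6\|D^*\omega\|\|\psi\|.$$
\end{lemma}

\begin{proof}
The dimension bound follows from the index. If $\Dir\psi=F^+\cdot\sigma p$ with $p\in\HH$, then (\ref{s1}) applied to $\psi\bar p$ gives $|p|^2\int\Omega\la\omega,F^+\ra=\int\la D^*\omega,a_{\psi\bar p}\ra$. This bounds $|p|$ as required.
\end{proof}

The \emph{index} of a quadratic form is the supremum of the dimensions of its negative definite subspaces.

\begin{lemma}\label{lemma:lin}
Let $Q$ be a real quadratic form on a finite-dimensional quaternionic vector space $V$. If $\sum_qQ(\psi q)<0$ for all $\psi\ne0$, then $Q$ has index at least $\dim_\HH V$.
\end{lemma}

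\begin{proof}
If the index is $m$, then $Q\ge0$ on a real subspace $N$ of codimension $m$. The subspace $\bigcap_qNq$ has codimension at most $4m$, and by hypothesis it is zero.
\end{proof}

\section{Deformation of a single connection}

\subsection{Proof of Theorem \ref{thm:sub}(a)}

Let $\cC$ be the union of the gauge translates of a path component of $\{\|F^+\|^2<e_1\}$, where $0<e_1<\infty$. Choose $\eps$ so small that $e:=\inf_\cC\cE<e_1$. If $e=0$, then $\cC$ contains an instanton by Theorem \ref{thm:DW}, and we are done. Suppose for contradiction that $e>0$.

\medskip
\noindent\emph{Step 1: Gluing.} Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $A'$ be a connection on $S^4$, trivialized near the origin of a stereographic chart. Let $B$ be a connection on $\R^4\cup\{\infty\}$, trivialized outside the unit ball, and let $B_\lambda$ be its pullback by $x\mapsto x/\lambda$. For a small fixed $s$, define $A'\natural_\lambda B$ to be $B_\lambda$ for $|x|\le\lambda$,
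$$\big(1-\chi(|x|/\lambda)\big)A'+\chi(|x|/s)B_\lambda\quad\text{for }\lambda\le|x|\le2s,$$
and $A'$ elsewhere. Since $|A'|\le C$ and $|B_\lambda|\le C\lambda|x|^{-2}$, we have
\begin{equation}\label{additive}
\|F^+_{A'\natural_\lambda B}\|^2\to\|F_{A'}^+\|^2+\|F_B^+\|^2\quad\text{as }\lambda\to0,
\end{equation}
uniformly over compact families of data.

We need the analogue for $\cE$ of Taubes's interaction estimate \cite[\S6]{T2}. Suppose that $A'$ is smooth and $B$ is anti-self-dual, and use radial gauges at $0$ and $\infty$. Then $|A'|\le C|x|$ and
$$B=|x|^{-4}\iota_x\mu+O(|x|^{-4}),$$
where $\mu\in\Lambda^+\otimes\mathfrak{su}(r)$ vanishes only if $F_B(\infty)=0$. The self-dual curvature $F^+$ of $A'\natural_\lambda B$ is uniformly bounded. For $|x|\ge2\lambda$, the difference $F^+-F_{A'}^+$ is $O(\lambda^2|x|^{-2})$, and it equals $D_{A'}^+(\chi B_\lambda)+O(\lambda^4|x|^{-6})$. With $\omega=W'(F_{A'}^+)$, it follows that
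$$\cE(A'\natural_\lambda B)=\cE(A')+\int_{|x|\ge\sqrt\lambda}\la\omega,D^+_{A'}(\chi B_\lambda)\ra+O(\lambda^3)=\cE(A')+O(\lambda^2).$$
If $A'$ is critical for $\cE$, then $D\omega=0$, and Stokes's theorem gives
\begin{equation}\label{interaction}
\cE(A'\natural_\lambda B)=\cE(A')-c_*\lambda^2\la\mu,\omega(0)\ra+O(\lambda^{5/2})
\end{equation}
for a constant $c_*>0$. All of this applies equally to gluing at several distinct points.

\medskip
\noindent\emph{Step 2: Minimizing sequences do not concentrate.} Suppose that $A_n\in\cC$, $\cE(A_n)\to e$, and $\Sigma\ne\emptyset$ in Lemma \ref{lemma:cpt}. Then $\cE(A_\infty)\le e$. Let $A'$ be near $A_\infty$. We claim that gluing arbitrary instantons of charges $k_x$ to $A'$, at arbitrary distinct points and with $\lambda$ small, produces an element of $\cC$.

Take $s$ small and then $n$ large. Using a cutoff, deform $A_n$ linearly so that it equals $A_\infty$ outside the balls $B_s(x)$, $x\in\Sigma$. By local uniform convergence, convexity, and lower semicontinuity, this raises $\|F^+\|^2$ by at most $o(1)$. Next, cut off $A_\infty$ to make it trivial on the annuli $B_{3s}(x)\setminus B_{2s}(x)$, which changes the curvature by $O(s)$ in $L^2$. The result lies in $\cC$. It is the connected sum of a cutoff of $A_\infty$ with connections $B_x$ of charge $k_x$, and the $L^6$ bound makes $\|F^+_{B_x}\|$ small. Shrinking the $B_x$ by dilations does not change the energy.

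By Theorem \ref{thm:DW}, each $B_x$ can be smoothed and then deformed to an instanton with decreasing energy. The moduli space of $\SU(r)$ instantons of each charge is path-connected (\cite{T2}, \cite[Theorem 1.2]{DW}), as are the spaces of gluing points and local trivializations. The claim now follows by applying (\ref{additive}) along a compact path of data.

Letting $\lambda\to0$, the claim gives $\cE(A')\ge e$ for all smooth $A'$ near $A_\infty$. Hence $A_\infty$ is a local minimizer with $\cE(A_\infty)=e$, and it is smooth by Lemma \ref{lemma:crit}. Take $A'=A_\infty$, and glue instantons with $\mu\ne0$ at points where $\omega\ne0$. The representation of $\SO(4)\times\SU(r)$ on $\Lambda^+\otimes\mathfrak{su}(r)$ is irreducible and nontrivial, so we can rotate each instanton to make $\la\mu,\omega(0)\ra>0$. Then (\ref{interaction}) contradicts the definition of $e$.

\medskip
\noindent\emph{Step 3: The compact case.} By Step 2, $\|F\|_6$ is bounded on $\cC\cap\{\cE\le e+\gamma\}$ for some $\gamma>0$ with $e+\gamma<e_1$. Weak limits from this set remain in $\cC$, by linear interpolation as above. Fix any $z$ in \S\ref{ss:spin}. The function $\int\Omega\rho_A$ is bounded on $\cC$ and weakly continuous. For small $\delta>0$, the functional
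$$\cE(A)+\delta\int\Omega\rho_A$$
therefore has a minimizer $A_\delta$ in $\cC$. Modulo gauge, a sequence of these converges weakly to a minimizer of $\cE$ as $\delta\to0$. Along this sequence, $\int\Omega|F^+|^2$ is bounded away from zero.

By (\ref{rhovar}), $\omega=W'(F^+_{A_\delta})$ satisfies $D^*\omega=-2\delta\,\iota_{\nabla\Omega}{*F}$. Lemma \ref{lemma:V} provides $\psi$ with $\|\psi\|=1$ and $\|\Dir\psi\|_6\le C\delta$. By (\ref{Ehess}) and Lemma \ref{lemma:spin}, the Hessian $Q$ at $A_\delta$ satisfies
$$0\le\sum_qQ(a_{\psi q})\le C\delta^2-4\delta\int\Omega^2|\psi|^2.$$
Elliptic estimates bound $\psi$ uniformly in $L^\infty$, so the last integral is bounded away from zero. This is a contradiction for small $\delta$.\qed

\subsection{Proof of Theorem \ref{thm:flow}}

Write $\mathcal V(A)=\|D_A^*F_A\|_{H_A^{-1}}$, which is continuous in $A$ \cite[Appendix B]{DW}. The next lemma uses covariant heat estimates of the kind found in \cite{OT}.

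\begin{lemma}\label{lemma:drop}
A smooth solution of (\ref{ymf}) with $\YM(A(0))\le E_0$ satisfies
$$\mathcal V(A(0))^2\le C(E_0)\big(\YM(A(0))-\YM(A(1))\big).$$
\end{lemma}

\begin{proof}
Put $w=D^*F$, so that the energy drop is $\int_0^1\|w\|^2dt$. Since $D^*w=0$, the Weitzenb\"ock formula gives $|\partial_tw+\nabla^*\nabla w|\le C(1+|F|)|w|$. Let $b$ solve $\partial_tb=-\nabla^*\nabla b$, with $\|b(0)\|_{H^1_A}=1$.

By Kato's inequality, $|b(t)|\le e^{t\Delta}f$, where $f=|b(0)|$ has $H^1$ norm at most one. Write $f=\sum_{j\ge0}f_j$, where $f_j$ is the component with spectrum of $1-\Delta$ in $[4^j,4^{j+1})$. Then $\|e^{t\Delta}f_j\|_\infty\le C4^je^{-4^jt}\|f_j\|$ for $t\le1$, and so
$$\int_0^1\|b\|_\infty^2\,dt\le C\sum_{i,j}2^{-|i-j|}\big(2^i\|f_i\|\big)\big(2^j\|f_j\|\big)\le C.$$
Next, we have
$$\tfrac12\tfrac d{dt}\|\nabla b\|^2+\|\nabla^*\nabla b\|^2\le C\|w\|\|b\|_\infty\|\nabla b\|.$$
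This bounds $\sup_t\|\nabla b\|$ and then $\int_0^1\|\nabla^*\nabla b\|^2dt$ in terms of $E_0$. Finally, integrating the derivative of $(1-t)\int\la w,b\ra$ gives
$$\Big|\int\la w(0),b(0)\ra\Big|\le C\int_0^1\|w\|\big(\|\nabla^*\nabla b\|+(1+\|F\|)\|b\|_\infty\big)\,dt.$$
The lemma follows by Cauchy-Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By long-time existence \cite{W} and Lemma \ref{lemma:drop}, there is $0<\gamma<\min\{1,\eta/2\}$ with the following property. Any smooth connection with energy at most $\YM(A_0)+1$ and $\mathcal V\ge\eta/2$ loses energy at least $2\gamma$ in unit time under (\ref{ymf}).

Suppose that our path has reached a connection of energy $c$, with $4\pi^2(k+2)\le c\le\YM(A_0)$. By Theorem \ref{thm:sub}(a), there is a polygonal path of smooth connections from it to $\cA_{c-\gamma}$, lying within $\cA_{c+\gamma}$. Follow this path with $L^2$ speed at most $\eta/2$, and stop at the first moment when either $\mathcal V\ge\eta/2$ or $\YM\le c-\gamma$. Property (1) holds along the way. Then run (\ref{ymf}) for unit time. In either case, the energy is now at most $c-\gamma$.

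After finitely many such steps, the energy is below $4\pi^2(k+2)$, and Theorem \ref{thm:DW} gives (3). During a step, the energy can increase only while it lies in $[c-\gamma,c+\gamma]$, and it never exceeds $c+\gamma$ afterwards. This gives (2).
\end{proof}

\section{Deformation of families}

Throughout this section, $r=2$. Fix $\eps>0$ and levels $0<e_0<e_1$. Constants may depend on these numbers and on $k$. Note that $\cE(A)\le e_1$ implies $\|F_A\|^2\le E_1:=8\pi^2k+2e_1$.

\subsection{The repulsive term}

Set $K(x,y)=-|x-y|$ and
$$u_A(x)=\int K(x,y)\rho_A(y)\,dV(y),\qquad P(A)=\frac12\int u_A\rho_A.$$
Since $\rho_A\in L^3$, we have $u_A\in C^2$; also $|du_A|\le\|F\|^2$. By (\ref{rhovar}),
\begin{equation}\label{Phess}
P''(a,b)=\int u_A\rho''(a,b)+\iint d_xd_yK\big(J(a)(x),J(b)(y)\big).
\end{equation}
Let $F^-\cdot\psi\in\Gamma(\Sp^-)$ denote Clifford multiplication combined with the inner product on $\g$. We call $\psi$ \emph{balanced} on a ball $B$ if $\int_BF^-\cdot\psi=0$ in the radial trivialization of $\Sp^-$. This is a single $\HH$-linear condition.

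\begin{lemma}\label{lemma:P}
There is a constant $C_0$, independent of $z$, as follows. Suppose that $\cE(A)\le e_1$ and that $\psi$ is balanced on each of a collection of disjoint balls $B$ of radius $s\le\frac12$. Then
$$\sum_qP''(a_{\psi q},a_{\psi q})\le C_0\big(\|\psi\|^2+\|\Dir\psi\|^2\big)-\frac3s\sum_B\Big(\inf_B\Omega\Big)\|F^-\|^2_{L^2(B)}\|\psi\|^2_{L^2(B)}.$$
\end{lemma}

\begin{proof}
With $\mathbf n=(x-y)/|x-y|\in\R^5$, we have
$$L_xK=-\frac{3\Omega(x)}{|x-y|}+O(1),\qquad d_xd_yK(X,Y)=\frac{X\cdot Y-(X\cdot\mathbf n)(Y\cdot\mathbf n)}{|x-y|}.$$
Apply (\ref{s3}) to the first term of (\ref{Phess}). By H\"older's inequality, $\int|F^+(x)|^2|x-y|^{-2}dV(x)\le C$. Hence all contributions of $F^+$ to $Lu_A$ and to $J$ produce terms bounded by $C\|\psi\|^2$.

The contribution $J^-$ of $F^-$ to $J$ satisfies $\la J^-(a_\psi),X\ra=\la\xi,X\cdot\sigma\ra$, where
$$\xi=F^-\cdot\psi,\qquad|\xi|^2\le2|F^-|^2|\psi|^2.$$
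Identify the fibers at $x$ and $y$ by the radial trivialization if both lie in the same ball $B$, and by parallel transport otherwise. These identifications change $\sigma$, and tangent vectors viewed in $\R^5$, by $O(|x-y|)$. Up to the same error, $|x-y|\,d_xd_yK$ is an orthogonal projection of rank three. Thus (\ref{avg}) gives
$$\sum_qd_xd_yK\big(J^-(a_{\psi q})(x),J^-(a_{\psi q})(y)\big)=\frac{3\Omega(x)}{|x-y|}\la\xi(x),\xi(y)\ra+O\big(|\xi(x)||\xi(y)|\big).$$
Symmetrizing the first term of (\ref{Phess}) in $x$ and $y$, we obtain
$$\sum_qP''(a_{\psi q},a_{\psi q})\le C_0\big(\|\psi\|^2+\|\Dir\psi\|^2\big)-3\iint\frac{\Omega(x)}{|x-y|}\,\Theta(x,y),$$
where
$$\Theta(x,y)=|\psi(x)|^2|F^-(y)|^2+|\psi(y)|^2|F^-(x)|^2-\la\xi(x),\xi(y)\ra.$$
The bound on $|\xi|$ shows that $\Theta\ge0$. On $B\times B$ we have $|x-y|\le2s$, and the balancing condition gives $\iint_{B\times B}\Theta=2\|F^-\|^2_{L^2(B)}\|\psi\|^2_{L^2(B)}$.
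\end{proof}

\subsection{The perturbed functional}

We need a second term to handle bubbles at points where $F^+$ is abelian. Let $G:\Lambda^+\otimes\mathfrak{su}(2)\to[0,1]$ be smooth and invariant under $\SO(4)\times\SU(2)$, with $1-G$ compactly supported in the nonabelian set. For $\varrho\in(0,1)$, put
$$g_A(y)=\int(\varrho-|x-y|)_+\,G(F_A^+(x))\,dV(x).$$
We can choose $G$ and $\varrho$ so that
\begin{equation}\label{gzero}
\min g_A=0
\end{equation}
for every critical point $A$ of $\cE$, on any $\SU(2)$-bundle, with $e_0\le\cE(A)\le e_1$ and $\|F_A\|^2\le E_1$. Indeed, suppose that there were counterexamples for $\varrho_n\to0$ and functions $G_n$ whose zero sets exhaust the nonabelian set. By Lemma \ref{lemma:crit}, along a subsequence $F_n^+$ would take values in a fixed compact set of nonabelian elements on a fixed ball, a contradiction.

Choose $\theta>0$ so that for any set of at most $E_1/8\pi^2$ points, there is $z$ with $\Omega\ge2\theta$ on that set. Let $h_y(x)=-e^{N(1+x\cdot y)}$. Writing $w=x\cdot y$, we have
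$$\theta\Delta h_y+2|dh_y|=-Ne^{N(1+w)}\Big(\theta N(1-w^2)-4\theta w-2\sqrt{1-w^2}\Big).$$
For large $N$, the last factor is at least $\theta$ wherever $|x-y|\ge\varrho/2$. Since $|d\Omega|\le1$, we may fix $N$ so that, for every $z$,
\begin{equation}\label{Lh}
Lh_y(x)\le-(C_0+3)\quad\text{whenever }|x-y|\ge\varrho/2\text{ and }\Omega(x)\ge\theta.
\end{equation}

For $0<\delta\le1$, let $\nu_A$ be the probability measure proportional to $e^{-g_A/\sqrt\delta}\,dV$. Define
$$h_A=\int h_y\,d\nu_A(y),\qquad\cE_\delta(A)=\cE(A)+\delta\Big(P(A)+\int h_A\rho_A\Big).$$
This is a gauge-invariant $C^2$ functional, and on all connections
\begin{equation}\label{close}
|\cE_\delta-\cE|\le C\delta(1+\cE).
\end{equation}

We record its variations when $\cE(A)\le e_1$. The function $h_A$ is bounded in $C^2$ and depends on $A$ only through $F^+$. Its first and second derivatives with respect to $F^+$, as multilinear maps from $L^2$ to $C^1$, are $O(\delta^{-1/2})$ and $O(\delta^{-1})$. With $v_A=u_A+h_A$, we find
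\begin{equation}\label{first}
\cE_\delta'(a)=\int\la\omega_A,D^+a\ra+\delta\int dv_A(J(a)),\qquad\omega_A=W'(F^+)+\sqrt\delta\,f_AG'(F^+),
\end{equation}
where
$$f_A(x)=\int(\varrho-|x-y|)_+\Big(\int(h_A-h_y)\rho_A\Big)d\nu_A(y).$$
Both $v_A$ and $f_A$ are uniformly bounded and uniformly Lipschitz. The Hessian is
\begin{equation}\label{second}
\begin{split}
Q(a,b)={}&\int\la\omega_A\#a,b\ra+W''(F^+)(D^+a,D^+b)\\
&+\delta P''(a,b)+\delta\int h_A\rho''(a,b)+R(a,b),
\end{split}
\end{equation}
where the remaining derivatives of $h_A$ contribute
$$|R(a,b)|\le C\|D^+a\|\|D^+b\|+C\sqrt\delta\big(\|D^+a\|\|b\|+\|a\|\|D^+b\|\big).$$
From (\ref{rhovar}), (\ref{Phess}), and Hardy's inequality, we also have
\begin{equation}\label{hardy}
|P''(a,b)|+\Big|\int h_A\rho''(a,b)\Big|\le C\|a\|\|b\|_{H^1_A}.
\end{equation}

\subsection{Non-concentration}

Let $S(A)=\int|F_A|^6$.

\begin{prop}\label{prop:nobubble}
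For each $\delta\in(0,1]$ there is $\Lambda_\delta<\infty$ as follows. If $\cE(A)\le e_1$ and $A$ is critical for $\cE_\delta+tS$ for some $t\ge0$, then $S(A)<\Lambda_\delta$.
\end{prop}

\begin{proof}
Suppose that $A_n$ is a sequence of such connections with $S(A_n)\to\infty$. We will test the equation against a dilation of the smallest bubble.

Let $\lambda_n$ be the largest radius for which every ball has $\int|F_n|^2\le\eps_0$. Then $\lambda_n\to0$. Our functionals are rotation-invariant, so we may assume that equality is attained on a ball centered at the origin of a fixed stereographic chart, whose metric is Euclidean at the origin. Apply Lemma \ref{lemma:cpt}. Choose $r_0$ so that $\{|x|\le r_0\}$ meets $\Sigma$ only at $0$, and so that $F_n^+$ has small $L^2$ norm there.

Use tildes for objects in the coordinate $y=x/\lambda_n$, with the flat metric. We have $\tilde F_n^+\to0$ in $L^6$. By the local estimates in Lemma \ref{lemma:cpt}, $\tilde F_n$ is bounded in $L^2\cap L^6$ on $\{|y|\le r_0/\lambda_n\}$, and a subsequence of $\tilde A_n$ converges modulo gauge to a nonflat anti-self-dual connection $B$ of finite energy on $\R^4$. The connections converge locally uniformly and the curvatures converge in $L^6_{loc}$.

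Let $y_0$ be the center of mass of $|F_B|^2$, and let $\alpha=\iota_{y-y_0}F_B$. Write $\cD=(D^*,\sqrt2D^+)$. Then
$$\cD_B\alpha=0,\qquad|\alpha|=O(|y|^{-3}),\qquad J(\alpha)=-|F_B|^2(y-y_0).$$
With $u_B$ and $S$ defined using the flat metric, it follows that $\int J(\alpha)=0$ and
\begin{equation}\label{dilate}
c_1:=\int du_B(J(\alpha))=\frac12\iint|y-y'|\rho_B(y)\rho_B(y')>0,\qquad S'(\alpha)=8S(B)>0.
\end{equation}

Take cutoffs $\chi_n$ at radii tending to infinity so slowly that $\cD_{\tilde A_n}(\chi_n\alpha)\to0$ in $L^{4/3}\cap L^6$. The Weitzenb\"ock formula for $\cD\cD^*$ involves only $F^+$, so $\|w\|_4\le C\|\cD^*w\|$ for $w$ compactly supported in $\{|y|<r_0/\lambda_n\}$. By duality, we can solve
$$\cD\beta_n=\cD(\chi_n\alpha)$$
on this ball with $\|\beta_n\|\to0$. Summing interior estimates over balls of fixed size shows that $\beta_n$ and $\nabla\beta_n$ tend to zero in $L^6$ on the ball of half the radius.

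Let $a_n=\chi(4|x|/r_0)(\chi_n\alpha-\beta_n)$, viewed as a 1-form on $S^4$. Then $D^+a_n=-(d\chi\wedge\beta_n)^+$ is supported in a fixed annulus. Near this annulus $A_n$ is bounded in $W^{1,6}$ and $\cD\beta_n=0$. At the original scale, $\beta_n$ has $L^2$ norm $o(\lambda_n)$. Hence $\|D^+a_n\|_6=o(\lambda_n)$, and
$$\int\la\omega_{A_n},D^+a_n\ra=o(\lambda_n).$$

The vector fields $X_n(y)=(\nabla v_{A_n})(\lambda_ny)$ are uniformly bounded. For bounded $y$, the charge lying outside the rescaled ball of large radius $M$ contributes $O(1/M)$ to $X_n(y)-X_n(0)$, and $h_{A_n}$ contributes $O(\lambda_n)$. Thus a subsequence of $X_n$ converges locally uniformly to $\nabla u_B$ plus a constant vector. Since $\tilde a_n-\chi_n\alpha\to0$ in $L^2$ and $\int J(\alpha)=0$, we get
$$\int dv_{A_n}(J(a_n))=\lambda_n(c_1+o(1)).$$
Similarly, $D(\tilde a_n-\chi_n\alpha)\to0$ in $L^6$ gives $S'(a_n)=\lambda_n^{-8}(8S(B)+o(1))$. By (\ref{first}) and (\ref{dilate}), both $\cE_\delta'(a_n)$ and $S'(a_n)$ are positive for large $n$, contradicting criticality.
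\end{proof}

\subsection{The index bound}

\begin{thm}\label{thm:index}
For all sufficiently small $\delta$, every critical point of $\cE_\delta$ on $E$ with $e_0\le\cE\le e_1$ has index at least $k+1$.
\end{thm}

\begin{proof}
Suppose that $\delta_n\to0$ and that $A_n$ are critical points in this range whose Hessians $Q_n$ have index at most $k$. By (\ref{first}), $\omega_n=\omega_{A_n}$ satisfies
\begin{equation}\label{EL}
|D_n^*\omega_n|\le C\delta_n|F_n|,
\end{equation}
so Lemma \ref{lemma:crit} applies to a subsequence. Call $x\in\Sigma$ \emph{good} if $\omega_\infty(x)$ is nonabelian, and \emph{bad} otherwise.

Choose $z$ with $\Omega\ge2\theta$ on $\Sigma$. Fix a small $s\le\varrho/2$ such that the balls $B_{4s}(x)$, $x\in\Sigma$, are disjoint, $\Omega\ge\theta$ on them, $\omega_\infty$ is nonabelian on the closures of the good ones, and
\begin{equation}\label{schoice}
3\theta/s\ge C_0+3+2\sup_y\|Lh_y\|_\infty.
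\end{equation}
Let $U=S^4\setminus\bigcup_{x\in\Sigma}B_s(x)$. Call $\psi$ \emph{admissible} if it is balanced on $B_s(x)$, with respect to $A_n$, for every good $x$. Below, $n$ is large and constants are independent of $n$.

\medskip
\noindent\emph{Step 1: The averaged Hessian.} We claim that admissible $\psi$ satisfy
\begin{equation}\label{trace1}
\sum_qQ_n(a_{\psi q})\le C\|\Dir\psi\|_6^2+\delta_n\big(C\|\psi\|_{L^2(U)}^2-2\|\psi\|^2\big).
\end{equation}
We have $\|F_n^-\|_{L^2(B_s(x))}\ge1$ for $x\in\Sigma$. By (\ref{second}), Lemmas \ref{lemma:spin} and \ref{lemma:P}, and Young's inequality, the left side is at most
$$C\|\Dir\psi\|_6^2+\delta_n\Big((C_0+1)\|\psi\|^2+2\int|\psi|^2Lh_{A_n}-\frac{3\theta}s\sum_{x\text{ good}}\|\psi\|^2_{L^2(B_s(x))}\Big).$$
The good balls are dealt with by (\ref{schoice}). If $x$ is bad, then $G(F_\infty^+)=1$ near $x$, so $g_{A_\infty}>0$ on $\overline{B_\varrho(x)}$. On the other hand, $\min g_{A_\infty}=0$ by (\ref{gzero}), and $g_{A_n}\to g_{A_\infty}$ uniformly. Therefore $\nu_{A_n}(B_\varrho(x))\to0$. By (\ref{Lh}), we get $2Lh_{A_n}\le-(C_0+3)$ on $B_s(x)$, which proves (\ref{trace1}).

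\medskip
\noindent\emph{Step 2: Improved test fields.} Let $\zeta_n=(\operatorname{dist}(\cdot,\Sigma)-s_n)_+$, or $\zeta_n=1$ if $\Sigma=\emptyset$. Here $s_n\to0$ so slowly that, on the support of $\zeta_n$, we have $A_n-A_\infty\to0$ uniformly and $\omega_n-\omega_\infty\to0$ in $L^\infty\cap W^{1,6}$. For $0<t\le1$, set
$$T\psi=a_\psi+b_\psi,\qquad b_\psi=-t\zeta_n^2\,\omega_n\#a_\psi.$$
The elliptic estimate for $\Dir_{A_\infty}$, applied to $\zeta_n^2\psi$, and the Sobolev inequality give
$$\|b_\psi\|_{H^1_{A_n}}\le Ct\big(\|\zeta_n\psi\|+\|\Dir\psi\|\big).$$
Both $F_n^+$ and $\omega_n$ are bounded on the support of $\zeta_n$. Writing $a=a_\psi$ and $b=b_\psi$, (\ref{second}) and (\ref{hardy}) therefore yield
$$Q_n(a+b)\le Q_n(a)-2t\int\zeta_n^2|\omega_n\#a|^2+C\big(\|D^+a\|+\sqrt{\delta_n}\|a\|+\|b\|_{H^1_{A_n}}\big)\|b\|_{H^1_{A_n}}.$$
Combining this with (\ref{s2}) and (\ref{trace1}), we obtain for admissible $\psi$
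\begin{equation}\label{trace2}
\begin{split}
\sum_qQ_n(T(\psi q))\le{}&C\|\Dir\psi\|_6^2+\delta_n\big(C\|\psi\|_{L^2(U)}^2-\|\psi\|^2\big)\\
&+Ct^2\|\zeta_n\psi\|^2-4t\int\zeta_n^2\,\Omega\,|[\omega_n,\psi]|^2.
\end{split}
\end{equation}
By Lemma \ref{lemma:lin} applied to $Q_n\circ T$, it suffices to find a quaternionic space of admissible $\psi$, of dimension at least $k+1$, on which the left side is negative definite. There are two cases.

\medskip
\noindent\emph{Step 3: At most $k$ good points.} The admissible elements of $V_{A_n}$ form a space of quaternionic dimension at least $(2k+1)-k=k+1$. By Lemma \ref{lemma:V} and (\ref{EL}), they satisfy $\|\Dir\psi\|_6\le C\delta_n\|\psi\|$. Take $t=\delta_n^{2/3}$.

Suppose that along a subsequence there are such $\psi_n$, with $\|\psi_n\|=1$, for which the left side of (\ref{trace2}) is nonnegative. Dividing by $\delta_n$ gives
$$1+4\delta_n^{-1/3}\int\zeta_n^2\,\Omega\,|[\omega_n,\psi_n]|^2\le C\|\psi_n\|^2_{L^2(U)}+o(1).$$
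A further subsequence converges locally uniformly on $S^4\setminus\Sigma$ to a solution of $\Dir_{A_\infty}\psi=0$. The inequality shows that $\psi\not\equiv0$ and $[\omega_\infty,\psi]=0$. But then $\psi$ vanishes on the nonempty open set where $\omega_\infty$ is nonabelian. This contradicts unique continuation for the Dirac operator.

\medskip
\noindent\emph{Step 4: At least $k+1$ good points.} Let $x$ be a good point. In a radial gauge for $A_\infty$ about $x$, cut off $A_n$ between the radii $3s$ and $4s$ and extend it trivially. This gives connections $B_n$ on $S^4$ of charge $k_x\ge1$. They converge away from $x$ to a smooth connection $B_\infty$ on the trivial bundle with $|B_\infty|\le Cs$. The untwisted Dirac operator on $S^4$ is invertible, so we may assume that $s$ was chosen small enough for $\Dir_{B_\infty}$ to be injective.

The kernel of $\Dir_{B_n}$ has quaternionic dimension at least $2k_x\ge2$, so it contains a nonzero $\varphi_{n,x}$ which is balanced on $B_s(x)$. We claim that
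\begin{equation}\label{tail}
\|\varphi_{n,x}\|_{L^2(S^4\setminus B_s(x))}\le o(1)\,\|\zeta_n\varphi_{n,x}\|_{L^2(B_{2s}(x))}.
\end{equation}
Otherwise, along a subsequence we can normalize the left side to be one while the norm on the right stays bounded. By interior estimates we obtain a nonzero limit $\varphi$, with $\Dir_{B_\infty}\varphi=0$ away from $x$ and $|\cdot-x|\,\varphi\in L^2$. Cauchy-Schwarz gives $\varphi\in L^1$ and
$$\frac1\lambda\int_{B_\lambda(x)}|\varphi|\le C\big\|\,|\cdot-x|\,\varphi\big\|_{L^2(B_\lambda(x))}\to0\quad\text{as }\lambda\to0.$$
Cutting off at scale $\lambda$, we see that the equation holds weakly across $x$. Thus $\varphi$ is smooth, contradicting injectivity. This proves (\ref{tail}).

Let $\chi_x$ equal one on $B_{2s}(x)$ and be supported in $B_{3s}(x)$. The sections
$$\psi=\sum_{x\text{ good}}\chi_x\varphi_{n,x}\,p_x,\qquad p_x\in\HH,$$
are admissible, and they form a space of quaternionic dimension at least $k+1$. Interior estimates and (\ref{tail}) give
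$$\|\Dir\psi\|_6+\|\psi\|_{L^2(U)}\le o(1)\|\zeta_n\psi\|.$$
On the support of $\zeta_n\psi$, we have $\Omega|[\omega_n,\psi]|^2\ge c_2|\psi|^2$ for a constant $c_2>0$. The right side of (\ref{trace2}) is therefore at most
$$\big(o(1)+Ct^2-4c_2t\big)\|\zeta_n\psi\|^2-\delta_n\|\psi\|^2.$$
For a small fixed $t$ and large $n$, this is negative definite, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sub}(b)}

Let $\Gamma:(D^i,\partial D^i)\to(\cA_c,\cI)$, with $i\le k$. Choose a finite $e_1\le c-4\pi^2k$, and then $\eps,e_0>0$, such that
$$\max\cE\circ\Gamma<e_1-2e_0,\qquad3e_0<\min\{e_1,8\pi^2\}.$$
Take $\delta$ small enough for Theorem \ref{thm:index}. By (\ref{close}), we may also assume that $|\cE_\delta-\cE|<e_0$ where $\cE\le e_1$, and that $\cE_\delta>e_1-e_0$ where $\cE\ge e_1$. Let $\Lambda$ exceed both $\Lambda_\delta$ and $\max S\circ\Gamma$, and put
$$\cF=\cE_\delta+(S-\Lambda)_+^3.$$
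Then $\cF<e_1-e_0$ on $\Gamma(D^i)$ and $\cF<e_0$ on $\Gamma(\partial D^i)$. At a critical point with $2e_0\le\cF\le e_1-e_0$, we have $\cE<e_1$, so $S<\Lambda$ by Proposition \ref{prop:nobubble}. Hence $\cF=\cE_\delta$ nearby and $\cE>e_0$. The index there is at least $k+1$.

Let $X$ be the Banach manifold of $W^{1,6}$ connections modulo based gauge transformations. Give it the Finsler metric induced by $\|a\|_6+\|\nabla_Aa\|_6$. This norm controls $\|a\|_\infty$ uniformly in $A$, so along a path of finite length it stays equivalent to a fixed norm. Thus $X$ is complete.

We verify the Palais-Smale condition on $\{\cF\le e_1-e_0\}$, where $S$ is bounded. By weak compactness and the local slice theorem \cite[Theorems A and F]{We}, we may assume that a Palais-Smale sequence has the form $A_n=A+a_n$, with $D_A^*a_n=0$ and $a_n\to0$ weakly in $W^{1,6}$, hence uniformly. Then $D_{A_n}a_n=F_n-F_A+o(1)$ in $L^6$. Testing with $a_n$ in (\ref{first}) gives
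$$\int\big\la W'(F_n^+)+\sqrt\delta f_{A_n}G'(F_n^+),\,F_n^+-F_A^+\big\ra+t_n\int\big\la|F_n|^4F_n,\,F_n-F_A\big\ra\to0,$$
with $t_n\ge0$ bounded. The same expression with $F_A$ in place of $F_n$ in the first slots tends to zero by weak convergence, since the $f_{A_n}$ are precompact in $C^0$. Subtract the two. For small $\delta$, the functions $|\phi|^2+\sqrt\delta f_{A_n}G(\phi)$ are convex in $\phi$, so the term $\eps|\phi|^6$ forces $F_n^+\to F_A^+$ in $L^6$. The elliptic estimate for $D_A^*\oplus D_A^+$ now gives $a_n\to0$ in $W^{1,6}$.

Lemma \ref{lemma:deform} deforms the image of $\Gamma$ in $X$, within $\{\cF<e_1-e_0\}$, into $\{\cF<2e_0\}$. The projection to $X$ is a principal bundle, so the homotopy lifts relative to $\partial D^i$. Along it $\|F^+\|^2\le\cE<e_1$, and at the end $\|F^+\|^2<3e_0<8\pi^2$. After mollifying, we complete the deformation by Yang-Mills flow, using Theorem \ref{thm:DW}.\qed

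\subsection{Proof of Theorem \ref{thm:sub}(c)}

The obstruction is the Dirac index class of Atiyah and Jones \cite{AJ}. Since $E$ and $\Sp^\pm$ are quaternionic, the Dirac operator coupled to $E$ itself is real, of index $k$. These operators form a family over the space of connections modulo based gauge transformations. Let $w$ be the $(k+1)$-st Stiefel-Whitney class of its index. At an instanton the cokernel vanishes by the Lichnerowicz formula. The index therefore restricts to a vector bundle of rank $k$ on the moduli space, and $w$ restricts to zero.

By cutting off and shrinking, a unit instanton or anti-instanton can be made trivial outside a given ball, with energy arbitrarily close to $4\pi^2$. Glue $k+1$ such instantons and one fixed anti-instanton to the trivial connection, on disjoint balls away from the base point. Varying the gluing parameters of the instantons gives a family of charge $k$ over $\SO(3)^{k+1}$. Its energy can be made less than any $c>4\pi^2(k+2)$.

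By excision, the index of this family is $L_1\oplus\cdots\oplus L_{k+1}-\R$, where $L_j$ is the line bundle $\SU(2)\times_{\pm1}\R$ over the $j$-th factor. Hence $w$ pulls back to $\prod_jw_1(L_j)\ne0$. Restriction from the quotient of $\cA_c$ to the moduli space is therefore not injective on $H^{k+1}(\,\cdot\,;\mathbb Z/2)$. So the pair of quotients is not $(k+1)$-connected, and neither is $(\cA_c,\cI)$.\qed

\appendix

\section{A deformation lemma}

The following is a form of the usual index bound for min-max critical points, cf. \cite{LS}. We include a proof because our Hessians are not defined on a Hilbert space.

\begin{lemma}\label{lemma:deform}
Let $\cF$ be a $C^2$ function on a complete Finsler manifold, satisfying the Palais-Smale condition on $\{\cF\le c_1\}$. Suppose that all critical points with $c_0\le\cF\le c_1$ have index at least $k+1$. For $i\le k$, any map $\Gamma:(D^i,\partial D^i)\to(\{\cF<c_1\},\{\cF<c_0\})$ is homotopic within $\{\cF<c_1\}$, relative to $\partial D^i$, to a map into $\{\cF<c_0\}$.
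\end{lemma}

\begin{proof}
Let $c<c_1$ be the infimum of $\max\cF\circ\Gamma$ over the homotopy class, and suppose that $c\ge c_0$. The critical set at level $c$ is compact. Cover it by small balls $V_1,\dots,V_m$, each lying well inside a chart $Y\times\R^{k+1}$ on which $\partial_\xi^2\cF\le-\gamma<0$ in the variable $\xi\in\R^{k+1}$. Take the charts so small that on them $\cF$ is bounded away from $c_1$ and exceeds its values on $\Gamma(\partial D^i)$. Let $\chi_j$ be a cutoff in the $j$-th chart, equal to one on a uniform neighborhood of $V_j$.

Consider the following move in the $j$-th chart. Since $i\le k$, the map $-\partial_\xi\cF\circ\Gamma$ can be approximated on the support of $\chi_j\circ\Gamma$, to within any $\eta>0$, by a nowhere vanishing map $w$ into $\R^{k+1}$. Translate $\Gamma$ by $t\chi_jw/|w|$, for $0\le t\le s$. By Taylor's theorem, this changes $\cF$ by at most
$$\eta t\chi_j-\tfrac12\gamma t^2\chi_j^2.$$
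Fix $s$ so small that these moves are defined, and that any $m$ of them keep each $V_j$ inside $\{\chi_j=1\}$.

The standard deformation lemma \cite[Theorem II.3.11]{St} provides $0<\eta_1<\gamma s^2/4$ and a representative $\Gamma$ with $\cF<c+\eta_1$ everywhere and $\cF<c-\eta_1$ outside $\bigcup V_j$. Apply the $m$ moves in turn, with $\eta$ small enough to stay below $c_1$ and to have $m\eta s<\eta_1$. Every point gains less than $\eta_1$ in total from the first-order terms, while a point starting in $V_j$ loses $\gamma s^2/2$ at the $j$-th move. The resulting map has $\cF<c$ everywhere, a contradiction.
\end{proof}

\end{document}
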